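\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cone}{\mathscr{L}^{*,\circ}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
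\newcommand{\dd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jmp}{\mathbf{j}}
\newcommand{\ntr}{\mathbf{t}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title[Critical lines for Hitchin representations]{Critical lines in the spectrum of Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the resonances of a Hitchin representation of a closed surface group into $\mathrm{PSL}_d(\R)$, which appear as poles of its multivariate zeta function. We show that Selberg's description of the spectrum of a hyperbolic surface remains asymptotically true on the whole Hitchin component. Let $\alpha_k$ be a simple root and $\omega_k$ the corresponding fundamental weight. In a half-plane $\Re z\geq-\eps_0$, the resonances of the form $\frac12\alpha_k+z\omega_k$ satisfy the asymptotic Riemann hypothesis $\Re z=O(|z|^{-\kappa})$. They also obey a Weyl law, whose constant is the volume of a Liouville current. This determines the essential spectral gap on these $d-1$ complex lines and gives square root cancellation in a weighted prime orbit theorem. We obtain the same description on the complex lines through $\frac12\alpha_k+iT\omega_k$, $T\to\infty$, in every direction interior to the dual limit cone. The proofs rest on a semiclassical analysis on the limit curve, which is only of class $C^{1+\kappa}$.
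\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Throughout, $S$ is a closed oriented surface of genus $g\geq2$. A representation $\pi_1(S)\to\mathrm{PSL}_d(\R)$ is \emph{Fuchsian} if it is the holonomy of a hyperbolic metric followed by the irreducible representation of $\mathrm{PSL}_2(\R)$. It is \emph{Hitchin} if it can be deformed to a Fuchsian one \cite{Hit92}. A guiding question of higher Teichm\"uller theory is how much of the geometry of hyperbolic surfaces survives such a deformation. We ask this question for the spectrum.

\subsubsection{Fuchsian setting}
For a hyperbolic metric on $S$, consider the product $\prod(1-e^{-s\ell})^{-1}$ over the lengths $\ell$ of the primitive oriented closed geodesics. Selberg \cite{Sel56} showed that its poles in $\Re s>0$ are the numbers $s$ for which $s(1-s)$ is an eigenvalue of the Laplacian. Two facts follow. All but finitely many of these poles lie on the \emph{critical line} $\Re s=1/2$, and the number of those with $0\leq\Im s\leq T$ is asymptotic to $(g-1)T^2$. Both facts come from a self-adjoint elliptic operator on a compact manifold.

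\subsubsection{Higher rank setting}
No such operator is known for a general Hitchin representation. There is, however, a spectrum. Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW26} attach to each Anosov subgroup a complex hypersurface of \emph{resonances}, and use it to continue the multivariate zeta function meromorphically. They identify the leading real part of this hypersurface with the critical hypersurface $\mathbf C$ of the group, and they ask how far the other resonances stay from it.

The existing results \cite{PS24,DMS25,CS24} give thin resonance-free strips next to $\mathbf C$, on complex lines through the origin. To our knowledge, for a non-Fuchsian Hitchin representation, neither the true width of a resonance-free strip nor the asymptotic number of resonances in a strip has been determined.

\subsubsection{Content of the present paper}
We prove that every Hitchin representation into $\mathrm{PSL}_d(\R)$ has $d-1$ critical lines, one for each simple root. Their position does not depend on the representation. Resonances converge to these lines at a polynomial rate and are distributed along them according to a Weyl law. The result is not perturbative, and no genericity or Diophantine condition is needed.

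\subsection{Zeta functions and Liouville currents}

Let $\Gamma<\mathrm{PSL}_d(\R)$ be the image of a Hitchin representation. We identify it with $\pi_1(S)$. Let $\fa$ be the space of traceless real diagonal matrices, with simple roots and fundamental weights
\[
\alpha_k(a)=a_k-a_{k+1},\qquad \omega_k(a)=a_1+\dots+a_k,\qquad 1\leq k\leq d-1 .
\]
We write $\mu,\lambda:\Gamma\to\fa$ for the Cartan and Jordan projections. Let $\mathscr L$ be the asymptotic cone of $\mu(\Gamma)$, and let $\cone\subset\fa^*$ be the open cone of forms that are positive on $\mathscr L\setminus\{0\}$. Since $\Gamma$ is Borel Anosov \cite{Lab06}, this cone contains all the $\alpha_k$ and $\omega_k$. The zeta function of $\Gamma$ is the meromorphic continuation of the product over primitive conjugacy classes
\[
\zeta_\Gamma(s)=\prod_{[\gamma]}\big(1-e^{-s(\lambda(\gamma))}\big)^{-1},\qquad s\in\fa^*_\C .
\]
In the tube $\{\Re s\in\cone\}$ it has no zeros, and its poles are exactly the resonances $\sigma^{(d_s)}_{\mathrm{RS}}$ of \cite{GLW26} (Proposition \ref{prop:zeta} and Remark \ref{rem:resonances}). Poles are always counted with multiplicity.

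Let $\xi=(\xi^1,\dots,\xi^{d-1})$ be the limit map from the circle $\partial\Gamma$ to the flag manifold, and let $\partial^2\Gamma$ be the set of pairs of distinct points of $\partial\Gamma$. Represent $\xi^k(x)$ and $\xi^{d-k}(y)$ by unit vectors $X(x)\in\Lambda^k\R^d$ and $Y(y)\in\Lambda^{d-k}\R^d$, and set
\[
G(x,y)=\log|X(x)\wedge Y(y)|,\qquad (x,y)\in\partial^2\Gamma .
\]
The $k$-th \emph{Liouville current} is the $\Gamma$-invariant measure $\mathsf m_k$ on $\partial^2\Gamma$ given by
\[
\mathsf m_k([x,x']\times[y,y'])=|G(x,y)+G(x',y')-G(x,y')-G(x',y)| ;
\]
see \cite{Lab07,BCLS18,MZ19}. For $\varphi\in\cone$, the numbers $\varphi(\lambda(\gamma))$ are the periods of the translation flow on a compact quotient $\mathscr K_\varphi=\Gamma\backslash(\partial^2\Gamma\times\R)$, recalled in \S\ref{ssec:phase}. We let
\[
V_k(\varphi):=(\mathsf m_k\otimes\dd t)(\mathscr K_\varphi)\in(0,\infty).
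\]
This volume is linear in $\varphi$, see \eqref{eq:volume}.

\subsection{Critical lines}

\subsubsection{Location and density of the resonances}
Fix $1\leq k\leq d-1$ and restrict the zeta function to a complex line:
\[
\zeta_k(z):=\zeta_\Gamma\big(\tfrac12\alpha_k+z\omega_k\big),\qquad z\in\C .
\]

\begin{theorem}[Asymptotic Riemann hypothesis and Weyl law]\label{thm:main}
Let $\Gamma<\mathrm{PSL}_d(\R)$ be the image of a Hitchin representation. There exist $\eps_0,\kappa,C>0$ such that the multiset $\mathcal Z_k$ of poles of $\zeta_k$ in $\{\Re z\geq-\eps_0\}$ has the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Every $z\in\mathcal Z_k$ satisfies $|\Re z|\leq C(1+|z|)^{-\kappa}$.
\item For every $h>0$, as $T\to+\infty$,
\[
\sharp\{z\in\mathcal Z_k: T\leq\Im z\leq T+h\}\sim\frac{V_k(\omega_k)}{4\pi^2}\,hT .
\]
In particular, $\sharp\{z\in\mathcal Z_k: 0\leq\Im z\leq T\}\sim V_k(\omega_k)T^2/(8\pi^2)$.
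\end{enumerate}
\end{theorem}

\begin{example}[Fuchsian representations]
Let $m=k(d-k)/2$, and let $\ell$ denote hyperbolic length. For a Fuchsian representation, $\alpha_k\circ\lambda=\ell$, $\omega_k\circ\lambda=m\ell$ and $\mathsf m_k=2m\,\dd x\,\dd y/(x-y)^2$. Hence $V_k(\omega_k)=8\pi^2m^2(g-1)$. Selberg's variable is $\frac12+mz$, and (ii) gives his count $(g-1)(mT)^2$.
\end{example}

Thus $\zeta_k$ has finitely many poles in $\{\Re z>\eps\}$ if $\eps>0$, and infinitely many if $\eps<0$. Jakobson and Naud \cite{JN12} conjectured that, for convex cocompact surfaces, the corresponding threshold is half the critical exponent. The natural analogue in higher rank is $\frac12\mathbf C$. Since $\alpha_k\in\mathbf C$ by \cite{PS17}, Theorem \ref{thm:main} confirms this prediction on the lines $\frac12\alpha_k+\C\omega_k$.

\subsubsection{Transverse directions}
Theorem \ref{thm:main} is a consequence of the next result, which describes the resonance hypersurface near a critical line in an open set of directions.

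\begin{theorem}[Resonances near a critical line]\label{thm:transverse}
Let $\Gamma$ be as above and let $\varphi\in\cone$. There exist $\eps_0,\kappa>0$ such that the following holds for all $t_1<t_2$. As $T\to+\infty$, the poles of
\[
z\mapsto\zeta_\Gamma\big(\tfrac12\alpha_k+iT\omega_k+z\varphi\big)
\quad\text{in}\quad\{\Re z\geq-\eps_0,\ t_1\leq\Im z\leq t_2\}
\]
all satisfy $\Re z=O(T^{-\kappa})$, and their number is asymptotic to $V_k(\varphi)(t_2-t_1)T/(4\pi^2)$.
\end{theorem}

For $k=1$ and $\varphi=\omega_1+\omega_{d-1}$, the constant $V_k(\varphi)$ is, up to normalization, the Liouville volume of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS18}. This volume is therefore a density of resonances. For $d=3$, they showed that it is minimal exactly on the Fuchsian locus.

\subsubsection{Closed orbits}
For $\psi\in C_c^\infty(\R)$, let $\widehat\psi(z)=\int\psi(t)e^{zt}\dd t$.

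\begin{corollary}[Explicit formula]\label{cor:explicit}
Let $0<\eps_1<\eps_0$ be such that $\zeta_k$ has no pole on $\Re z=-\eps_1$. For $\psi\in C_c^\infty(\R)$ and $t\to+\infty$,
\[
\sum_{[\gamma]}\sum_{m\geq1}\omega_k(\lambda(\gamma))\,e^{-\frac12\alpha_k(\lambda(\gamma^m))}\,\psi\big(\omega_k(\lambda(\gamma^m))-t\big)
=\sum_{\substack{z\in\mathcal Z_k\\ \Re z>-\eps_1}}\widehat\psi(z)e^{tz}+O(e^{-\eps_1t}),
\]
where $[\gamma]$ runs over primitive conjugacy classes. In particular, for every $\eps>0$, the left-hand side is a finite sum of exponentials up to an error $O(e^{\eps t})$.
\end{corollary}

The squares of the weights in this sum add up to $e^{o(t)}$ at most, because $\alpha_k\in\mathbf C$. The last assertion is thus a form of square root cancellation.

We prove all these results under the assumptions (A1)--(A3) of \S\ref{ssec:assumptions}. These also hold for $\Theta$-positive Anosov representations into $\mathrm{SO}(p,q)$, $p<q$, when $k\leq p-2$.

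\subsection{Perspectives}

\subsubsection{Other frequencies}
We only treat resonances whose imaginary part is at bounded distance from one of the lines $\R\omega_k$. In other directions several Liouville currents interact, and our method gives no information. We do not know whether $\frac12\mathbf C$ remains the threshold there.

\subsubsection{A quantum Hamiltonian}
We do not claim that the resonances lie exactly on the critical lines, and we have not optimized $\eps_0$ and $\kappa$. Theorem \ref{thm:main} suggests that the imaginary parts are approximate eigenvalues of a self-adjoint operator. It would be interesting to construct such an operator geometrically, for instance from the convex projective structure when $d=3$.

\subsection{Comparison with earlier work}

\subsubsection{Zeta functions of Anosov representations}
Meromorphic continuation was proved in one variable in \cite{PS24,DMS25} and in several variables in \cite{GLW26}. The strips of \cite{PS24,DMS25,CS24} come from Dolgopyat's method, which does not identify their optimal width. For Axiom A flows, \cite{JT25} gives a sublinear lower bound on the number of resonances in some strip.

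\subsubsection{Smooth contact Anosov flows}
The closest result is due to Faure and Tsujii \cite{FT17}. For a $C^\infty$ contact Anosov flow, they show that the zeros of the semiclassical zeta function concentrate on the imaginary axis and satisfy a Weyl law; see also \cite{CG21}. The idea of weighting orbits by half the unstable Jacobian is taken from there. In our setting $\omega_k$ plays the role of the contact action and $\alpha_k$ that of the unstable Jacobian.

Their theorem does not apply here. The three-dimensional flow on $\mathscr K_{\omega_k}$ is in general only $C^{1+\kappa}$, with a small $\kappa$. The smooth flows of \cite{DMS25,GLW26} contain it as a nonsmooth trapped set of positive codimension.

\subsubsection{Methods}
We use the coding of Bowen--Series and Adler--Flatto \cite{BS79,AF91} and Ruelle's determinants \cite{Rue76}. For Fuchsian groups, Pollicott \cite{Pol91} related eigendistributions of the transfer operator to $\Gamma$-equivariant distributions on the circle. Anantharaman and Zelditch \cite{AZ07} related the latter to Wigner distributions. The use of semiclassical measures to obtain gaps on both sides of a band goes back to Dyatlov \cite{Dya16}.

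Three further ingredients make the proof work at low regularity.
\begin{itemize}
\item Parametrized by arc length in the $k$-th Grassmannian, the whole limit flag lies in a Sobolev space $H^\sigma$ with $\sigma>1/2$. This is what is needed to reach the critical line, however small the H\"older exponent may be.
\item The Wigner distribution of a resonant state is approximately a geodesic current, twisted by a cocycle proportional to $\Re z$. Compactness of $\mathscr K_\varphi$ forces the twist to be small.
\item The same argument gives a sharp Hilbert--Schmidt bound for the resolvent on both sides of the critical line. This bound is enough to compute the jump of its trace.
\end{itemize}

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{sec:boundary}, we describe the action of $\Gamma$ on its boundary circle.
\item In \S\ref{sec:spectral}, we realize the poles of $\zeta_\Gamma$ through a transfer operator on a Sobolev space.
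\item In \S\ref{sec:free}, we bound its resolvent away from the critical line.
\item In \S\ref{sec:weyl}, we count resonances and prove the results stated above.
\end{itemize}

\subsection{Notation and conventions}
The constants $C,c>0$ may change from line to line. They never depend on the frequency $T$ or on the words $v$ introduced below. Dependence on further parameters is shown by a subscript. We write $\langle u\rangle=(1+u^2)^{1/2}$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\Tr}$.

\section{Boundary dynamics}\label{sec:boundary}

We state our assumptions in \S\ref{ssec:assumptions} and recall the coding in \S\ref{ssec:coding}. The regularity of the limit flag is established in \S\ref{ssec:regularity}. In \S\ref{ssec:phase}, we identify $\partial^2\Gamma$ with the cotangent bundle of the circle.

\subsection{Assumptions}\label{ssec:assumptions}

Let $\Gamma\simeq\pi_1(S)$ be a subgroup of $\mathrm{PSL}_d(\R)$. Let $\Theta\subset\{1,\dots,d-1\}$ be invariant under $j\mapsto d-j$, and let $k\in\Theta$.
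\begin{itemize}
\item[\textbf{(A1)}] \textbf{Anosov property.} We have $\alpha_j(\mu(\gamma))\geq c|\gamma|-C$ for $j\in\Theta$ and $\gamma\in\Gamma$, where $|\gamma|$ is a word length. Moreover $k\pm1\in\Theta\cup\{0,d\}$.
\end{itemize}
Let $\cF$ be the manifold of flags of type $\Theta$. By (A1), there is a continuous equivariant limit map $\xi=(\xi^j)_{j\in\Theta}:\partial\Gamma\to\cF$, which sends distinct points to transverse flags. If $\gamma_n\to x\in\partial\Gamma$, the attracting flag in the Cartan decomposition of $\gamma_n$ converges to $\xi(x)$; see \cite{GGKW17,BPS19}. We set $\xi^0=0$ and $\xi^d=\R^d$.
\begin{itemize}
\item[\textbf{(A2)}] \textbf{Differentiability.} For $j=k$ and $j=d-k$, the curve $\xi^j(\partial\Gamma)$ is a $C^1$ submanifold of the Grassmannian, with tangent line $\Hom(\xi^j/\xi^{j-1},\xi^{j+1}/\xi^j)$.
\item[\textbf{(A3)}] \textbf{Root exponents.} We have $\sum_{\gamma\in\Gamma}e^{-t\alpha_j(\mu(\gamma))}<\infty$ for all $j\in\Theta$ and $t>1$.
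\end{itemize}

Hitchin representations satisfy these assumptions with $\Theta=\{1,\dots,d-1\}$ and any $k$. Indeed, (A1) is proved in \cite{Lab06}. Assumption (A2) follows from Labourie's Property (H), see \cite[Proposition 8.11]{PSW21} or \cite[Proposition 3.6]{Nol24}. Assumption (A3) holds because simple roots have critical exponent one \cite{PS17,PSW21}. For $\Theta$-positive Anosov representations into $\mathrm{SO}(p,q)$ and $k\leq p-2$, the corresponding facts are in \cite{PSW23}.

From now on, linear forms on $\fa$ are taken in the span $\fa_\Theta^*$ of the $\omega_j$, $j\in\Theta$. This span contains $\alpha_k=2\omega_k-\omega_{k-1}-\omega_{k+1}$. The Iwasawa cocycle $B$, with values in the dual of $\fa^*_\Theta$, is defined by
\[
\omega_j(B(\gamma,\mathsf f))=\log\frac{\|\gamma X_j\|}{\|X_j\|},\qquad j\in\Theta,
\]
where $X_j\in\Lambda^j\R^d$ represents the $j$-plane of $\mathsf f\in\cF$. It is real-analytic in $\mathsf f$. We write $B(\gamma,x)=B(\gamma,\xi(x))$, so that $B(\gamma_1\gamma_2,x)=B(\gamma_1,\gamma_2x)+B(\gamma_2,x)$. At the attracting fixed point of $\gamma$, one has $s(B(\gamma,x))=s(\lambda(\gamma))$.

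We identify $\partial\Gamma$ with $\T=\R/2\pi\Z$ in such a way that $\xi^k$ has constant speed. By (A2), $\Gamma$ acts on $\T$ by orientation-preserving $C^1$ diffeomorphisms, and
\begin{equation}\label{eq:derivative}
\gamma'(x)=e^{-\alpha_k(B(\gamma,x))}.
\end{equation}
We also set $\theta_\gamma(x):=\omega_k(B(\gamma,x))$. This is a smooth function of $\xi^k(x)$, hence a $C^1$ function of $x$.

\subsection{Coding}\label{ssec:coding}

\subsubsection{The Bowen--Series map}
Suppose we are given a finite alphabet $\mathcal A$, a transition relation $a\to b$, elements $g_a\in\Gamma$, and closed arcs $I_a,J_a\subset\partial\Gamma$. A \emph{word} of length $|v|=n\geq0$ is a sequence $v=a_0\cdots a_n$ with $a_{i}\to a_{i+1}$. We set
\[
g_v=g_{a_0}\cdots g_{a_{n-1}},\qquad I_v=g_vI_{a_n},\qquad J_v=g_v^{-1}J_{a_0},\qquad \Omega=\bigcup_aI_a\times J_a .
\]
Let $F$ be the map equal to $g_a^{-1}$ on $I_a\times J_a$. A pair in $\partial^2\Gamma$ is \emph{generic} if neither of its coordinates is in the $\Gamma$-orbit of an endpoint of some $I_a$ or $J_a$. An auxiliary hyperbolic metric on $S$ identifies $\partial\Gamma$ with the unit circle, whose metric we call \emph{round}.

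\begin{proposition}[Bowen--Series, Adler--Flatto]\label{prop:coding}
These data can be chosen, with $I_a,J_a$ nondegenerate and $I_a\cap J_a=\emptyset$, so that the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item We have $\partial\Gamma=\bigcup_aI_a$, $I_a=\bigcup_{b:\,a\to b}g_aI_b$ and $J_b=\bigcup_{a:\,a\to b}g_a^{-1}J_a$. In each union, the arcs have disjoint interiors. In particular, $F$ is a bijection of the set of generic points of $\Omega$.
\item On $I_{a_n}$, the round derivative of $g_v$ is comparable to the round length $r_v$ of $I_v$, and $ce^{-Cn}\leq r_v\leq Ce^{-cn}$.
\item The $\Gamma$-orbit of every generic pair meets $\Omega$. If $p\in\Omega$ is generic and $\gamma p\in\Omega$, then $\gamma$ is the product of the $g_a^{\pm1}$ through which some iterate $F^n$, $n\in\Z$, acts at $p$.
\end{enumerate}
\end{proposition}

Items (i) and (ii) express the Markov and expansion properties of the Bowen--Series map and the rectangular structure of its natural extension $F$; see \cite{BS79,AF91}. By \cite[Theorem 5.1]{AF91} (see also \cite{AK19}), $F$ is conjugate to the return map on the geodesics crossing a fundamental polygon, by a map given piecewise by finitely many elements of $\Gamma$. This gives (iii) for a dense set of pairs. It extends to all generic pairs, because near such a pair each condition $\gamma p\in\Omega$ and each finite itinerary is locally constant.

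We record some consequences. By (ii), $cn-C\leq|g_v|\leq Cn$. If $n\geq1$, then $g_v\neq1$: otherwise $a_0=a_n$, and repeating $v$ would contradict (ii). It follows that a word is determined by $g_v$ and its last letter. Indeed, these determine $I_v$, and of two words with the same $I_v$ one is a prefix of the other.

A word is \emph{periodic} if $n\geq1$ and $a_0=a_n$. The pair of fixed points of $g_v$ then lies in $\Omega$. By (iii), $v\mapsto[g_v]$ is a bijection from primitive periodic words, up to rotation, to primitive conjugacy classes, if we keep only those whose pair of fixed points is generic. The nongeneric pairs of fixed points form finitely many $\Gamma$-orbits. Each of these meets $\Omega$ in a finite set, and a point of the circle has at most two itineraries. Hence the bijection has only finitely many exceptions on each side.

\subsubsection{Matching of itineraries}
Let $\gamma\in\Gamma$. A word $v$ is \emph{$\gamma$-matched} if there is a word $v'$ with the same last letter and with $g_{v'}=\gamma g_v$. Then $v\mapsto v'$ is a bijection from $\gamma$-matched words to $\gamma^{-1}$-matched words, and $(vb)'=v'b$ for every admissible letter $b$. Let $\mathcal U_\gamma$ be the set of words that are not $\gamma$-matched. It is closed under taking prefixes. Let $\mathcal M_\gamma$ be the set of $\gamma$-matched words all of whose proper prefixes lie in $\mathcal U_\gamma$. The bijection above sends $\mathcal M_\gamma$ onto $\mathcal M_{\gamma^{-1}}$.

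\begin{lemma}\label{lem:matching}
The set $\mathcal U_\gamma$ contains at most $C_\gamma(n+1)$ words of length $n$.
\end{lemma}

\begin{proof}
We use the chordal distance on the unit circle and the round derivative $D$. For $h\in\Gamma$ we have $|hx-hy|^2=Dh(x)Dh(y)|x-y|^2$. Let $v=a_0\cdots a_n$ and $x\in I_v$, so that $Dg_v^{-1}(x)\asymp r_v^{-1}$. Since $\Omega$ stays away from the diagonal, the identity gives $Dg_v^{-1}\asymp r_v$ on $J_{a_0}$. Thus $J_v$ has length comparable to $r_v$. If $|y-x|\geq\delta$, the identity also gives $Dg_v^{-1}(y)\leq C_\delta r_v$, and therefore $g_v^{-1}y$ is within $C_\delta r_v$ of $J_v$.

Choose $x\in I_v$ and $y$ such that $p=(\gamma x,\gamma y)$ is a generic point of $\Omega$. Then $|x-y|\geq c_\gamma$. Suppose that $J_v$ is at distance more than $C_\gamma r_v$ from the endpoints of $J_{a_n}$, with $C_\gamma$ large. Then $g_v^{-1}y\in J_{a_n}$, so $(\gamma g_v)^{-1}p\in\Omega$. By Proposition \ref{prop:coding}(iii), $(\gamma g_v)^{-1}$ realizes an iterate $F^m$ at $p$. Its derivative at $\gamma x$ is at least $c_\gamma r_v^{-1}$, whereas negative iterates have bounded derivative there. So $m\geq0$ when $n$ is large, and $\gamma g_v=g_{v'}$, where $v'$ is the itinerary of $\gamma x$ of length $m$. The last letter of $v'$ is $a_n$, because $g_{v'}^{-1}\gamma x=g_v^{-1}x$ is interior to $I_{a_n}$. Hence $v$ is $\gamma$-matched.

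For a long unmatched word, the distance from $J_v$ to an endpoint of $J_{a_n}$ is therefore at most $C_\gamma$ times the length of $J_v$. For fixed $n$ and $a_n$, the arcs $J_v$ have disjoint interiors. So there are $O_\gamma(1)$ such arcs in each dyadic range of lengths, and only $O(n)$ ranges occur.
\end{proof}

\subsection{Regularity of the limit flag}\label{ssec:regularity}

Set $\ell_v=\max_{j\in\Theta}e^{-\alpha_j(\mu(g_v))}$. By (A1) and (A3), for all $t>1$ and $\delta>0$,
\begin{equation}\label{eq:ell}
e^{-C|v|}\leq\ell_v\leq Ce^{-c|v|},\qquad \sum_v\ell_v^t<\infty,\qquad \sum_{|v|=n}\ell_v\leq C_\delta e^{\delta n}.
\end{equation}
The last bound follows from the first two. Let $\cF_\C$ be the complex flag manifold, and let $N_a(r)$ be the $r$-neighborhood of $\xi(I_a)$ in $\cF_\C$.

\begin{lemma}\label{lem:contraction}
There is $r>0$ such that, for every word $v=a_0\cdots a_n$, the map $g_v$ is $C\ell_v$-Lipschitz on $N_{a_n}(r)$. On this set $B(g_v,\cdot)$ extends holomorphically, is $C$-Lipschitz, and equals $\mu(g_v)+O(1)$ as a linear form on $\fa_\Theta^*$.
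\end{lemma}

\begin{proof}
The element $g_v^{-1}$ maps the arc $J_{a_0}$ to a subarc of $J_{a_n}$ whose length tends to zero with $1/n$. So $g_v^{-1}$ approaches $J_{a_n}$ in $\Gamma\cup\partial\Gamma$, and the repelling flag in the Cartan decomposition of $g_v$ approaches $\xi(J_{a_n})$. For large $n$, this flag is thus uniformly transverse to a complex neighborhood of $\xi(I_{a_n})$. In the affine chart of flags transverse to its repelling flag, $e^{\mu(g_v)}$ acts linearly with norm $\ell_v$. This gives the first claim. Uniform transversality also gives $B(g_v,\cdot)=\mu(g_v)+O(1)$ on $\xi(I_{a_n})$. Finally, the cocycle relation writes $B(g_v,\cdot)$ as a sum of the functions $B(g_{a_i},g_{a_{i+1}\cdots a_n}\,\cdot\,)$. These are holomorphic if $r$ is small, and their Lipschitz constants are summable.
\end{proof}

Let $|I_v|$ be the length of $I_v$ in $\T$. By Lemma \ref{lem:contraction} and \eqref{eq:derivative}, for fixed $\varphi\in\cone$ and all $x\in I_{a_n}$,
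\begin{equation}\label{eq:distortion}
cn-C\leq\varphi(B(g_v,x))\leq Cn,\qquad g_v'(x)\asymp|I_v|,\qquad ce^{-Cn}\leq|I_v|\leq Ce^{-cn}.
\end{equation}

\begin{lemma}[Sobolev regularity]\label{lem:sobolev}
There exists $\sigma\in(\frac12,1)$ such that $A\circ\xi\in H^\sigma(\T)$ for every Lipschitz function $A$ on $\cF$.
\end{lemma}

\begin{proof}
For small $h>0$, let $W_h$ be the set of words $v$ that satisfy $|I_v|\leq C_1h$ and have no proper prefix with this property. The arcs $I_v$, $v\in W_h$, tile the circle. By \eqref{eq:distortion}, if $C_1$ is large, they satisfy $|I_v|\geq h$ and $|v|\geq c\log(1/h)$. The points $x$ and $x+h$ lie in equal or adjacent tiles, and $\xi(I_v)$ has diameter $O(\ell_v)$. Hence, by \eqref{eq:ell},
\[
\int_\T\operatorname{dist}(\xi(x+h),\xi(x))^2\,\dd x\leq Ch\sum_{v\in W_h}\ell_v^2\leq Ch\max_{v\in W_h}\ell_v^{1/2}\sum_v\ell_v^{3/2}\leq Ch^{1+\beta}
\]
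for some $\beta\in(0,1)$. This is integrable against $h^{-1-2\sigma}\dd h$ when $\sigma<(1+\beta)/2$.
\end{proof}

We fix such a $\sigma$ and set $\kappa:=\sigma-\frac12$, so that $H^\sigma\subset C^\kappa$. Then $B(\gamma,\cdot)\in H^\sigma$, and $\Gamma$ acts on $\T$ by $C^{1+\kappa}$ diffeomorphisms. By (A2), the tangent line to $\xi^k$ is a smooth function of $\xi$. So $\xi^k$ and $\theta_\gamma$ are also of class $C^{1+\kappa}$.

\subsection{Phase space}\label{ssec:phase}

Let $\Gamma$ act on $\T\times\R$ by
\begin{equation}\label{eq:action}
\gamma(x,\eta)=\Big(\gamma x,\ \frac{\eta+\theta_\gamma'(x)}{\gamma'(x)}\Big).
\end{equation}
This action preserves $\dd x\,\dd\eta$.

\begin{lemma}\label{lem:phase}
The map $(x,y)\mapsto(x,-\partial_xG(x,y))$ is an equivariant homeomorphism from $\partial^2\Gamma$ onto $\T\times\R$. It sends $\mathsf m_k$ to $\dd x\,\dd\eta$.
\end{lemma}

\begin{proof}
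Equivariance follows by differentiating, with respect to $x$, the identity
\[
G(\gamma x,\gamma y)=G(x,y)-\theta_\gamma(x)-\omega_{d-k}(B(\gamma,y)).
\]
Parametrize $y$ by arc length on $\xi^{d-k}$. Given $x\neq y$, transversality provides a basis $(e_i)$ with $\xi^j(x)=\langle e_1,\dots,e_j\rangle$ and $\xi^{d-j}(y)=\langle e_{j+1},\dots,e_d\rangle$ for $|j-k|\leq1$. The mixed derivative of $\log|X\wedge Y|$ does not depend on the normalization of $X$ and $Y$. By (A2), we may normalize them so that, at $(x,y)$, their derivatives $\dot X$ and $\dot Y$ are nonzero multiples of
\[
e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}\qquad\text{and}\qquad e_k\wedge e_{k+2}\wedge\dots\wedge e_d .
\]
Then $\dot X\wedge Y=X\wedge\dot Y=0$, and $\partial_y\partial_xG=(\dot X\wedge\dot Y)/(X\wedge Y)\neq0$. Thus $\partial_xG$ is strictly monotone in $y$. The map is therefore an open embedding, and it sends $\mathsf m_k$ to the Lebesgue measure on its image.

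We still write $\Omega$ for the image of $\Omega$. For $x\in I_v$, the element $g_v^{-1}$ contracts the fiber $\{x\}\times\R$ by a factor $O(e^{-c|v|})$, and it maps $\{x\}\times J_{a_0}$ into $\Omega$. Hence
\begin{equation}\label{eq:attractor}
\operatorname{dist}\big(g_v^{-1}(x,\eta),\Omega\big)\leq Ce^{-c|v|}\langle\eta\rangle,\qquad x\in I_v .
\end{equation}
The image of our map is invariant and contains a neighborhood of the compact set $\Omega$. By \eqref{eq:attractor}, it is all of $\T\times\R$.
\end{proof}

We identify $\partial^2\Gamma$ with $\T\times\R$. The boundaries of the rectangles $I_v\times J_{a_0}$ and $I_{a_n}\times J_v$ have measure zero. For $\varphi\in\cone$, the action
\begin{equation}\label{eq:flowspace}
\gamma(x,\eta,t)=\big(\gamma(x,\eta),\,t+\varphi(B(\gamma,x))\big)
\end{equation}
on $\T\times\R\times\R$ is properly discontinuous and cocompact \cite[Theorem 3.2.2]{Sam24}. The quotient is $\mathscr K_\varphi$. Define $\tau(x)=\varphi(B(g_a,g_a^{-1}x))$ for $x\in I_a$. By Proposition \ref{prop:coding}(iii), up to a null set, $\mathscr K_\varphi$ is the quotient of $\Omega\times\R$ by $(p,t)\mapsto(Fp,t-\tau(p))$. By \eqref{eq:distortion}, $\tau$ is cohomologous to a positive function, namely a long Birkhoff average. Therefore
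\begin{equation}\label{eq:volume}
V_k(\varphi)=\int_\Omega\tau\,\dd x\,\dd\eta .
\end{equation}

\section{Spectral theory}\label{sec:spectral}

We introduce the transfer operator in \S\ref{ssec:transfer} and a Fredholm determinant in \S\ref{ssec:fredholm}. We compare this determinant with $\zeta_\Gamma$ in \S\ref{ssec:zeta}. The symbolic calculus that we need is in \S\ref{ssec:quantization}.

\subsection{The transfer operator}\label{ssec:transfer}

Fix $\varphi\in\cone$. For $T$ large and $z\in\C$, we write
\[
s=s_T(z)=\tfrac12\alpha_k+iT\omega_k+z\varphi,\qquad \eps=\Re z .
\]
For $\gamma\in\Gamma$, define
\[
U_\gamma f=e^{-s(B(\gamma,\cdot))}f\circ\gamma=e^{-z\varphi(B(\gamma,\cdot))}\cdot(\gamma')^{1/2}e^{-iT\theta_\gamma}f\circ\gamma .
\]
Thus $U_\gamma$ is a unitary operator of $L^2(\T)$ followed by multiplication by $e^{-z\varphi(B(\gamma,\cdot))}$, and $U_{\gamma_1}U_{\gamma_2}=U_{\gamma_2\gamma_1}$. For a word $v=a_0\cdots a_n$, let
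\[
w_v=\mathbf 1_{I_{a_n}}e^{-s(B(g_v,\cdot))},\qquad \bL_vf=w_v\cdot f\circ g_v,\qquad \bL=\sum_{|v|=1}\bL_v .
\]
Then $\bL^n=\sum_{|v|=n}\bL_v$ for $n\geq0$, and $\partial_z\bL=-\bL\tau$. If $f$ is supported in the interior of $I_v$, then $\bL^{|v|}f=U_{g_v}f$.

By \eqref{eq:distortion}, we can fix $\eps_0>0$ so small that $\frac12\alpha_k-\eps_0\varphi\in\cone$ and
\begin{equation}\label{eq:weights}
\|w_v\|_\infty\leq Ce^{-c|v|}|I_v|^{\frac12-\kappa}
\end{equation}
uniformly for $z$ in any compact set $K\subset\{\Re z\geq-\eps_0\}$. We fix such a set $K$. All estimates below are uniform for $z\in K$.

For an arc $I$, let
\[
[f]_I^2=T^{-2\sigma}\iint_{I\times I}\frac{|f(x)-f(x')|^2}{|x-x'|^{1+2\sigma}}\,\dd x\,\dd x' .
\]
We work on the Hilbert space
\[
\cH=\bigoplus_aH^\sigma(I_a),\qquad \|f\|^2=\|f\|_{L^2}^2+\sum_a[f]_{I_a}^2 ,
\]
whose elements we view as piecewise continuous functions on $\T$. Let $\iota:\cH\to L^2(\T)$ be the inclusion. The Sobolev embedding, rescaled by $T$, gives
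\begin{equation}\label{eq:sup}
\|f\|_\infty\leq CT^{1/2}\|f\|,\qquad\text{and hence}\qquad\|\iota\|_{\HS}\leq CT^{1/2}.
\end{equation}
Let $\cH_0\subset\cH$ be the subspace of continuous functions. By the fractional Hardy inequality, $\cH_0=H^\sigma(\T)$, and on this subspace $\|f\|^2\asymp\sum_{\nu\in\Z}\langle\nu/T\rangle^{2\sigma}|\widehat f(\nu)|^2$.

Let $A\in H^\sigma(I_a)$ and let $\theta$ be real and Lipschitz. Splitting the increment of a product into three terms and using \eqref{eq:sup}, we obtain
\begin{equation}\label{eq:product}
[Ae^{iT\theta}f]_{I_a}\leq\|A\|_\infty\big([f]_{I_a}+C_\theta\|f\|_{L^2}\big)+CT^{-\kappa}\|A\|_{H^\sigma}\|f\| .
\end{equation}
Here $\|A\|_{H^\sigma}$ is the usual norm, independent of $T$. In particular, $\bL$ and $\tau$ are bounded on $\cH$, and each $U_\gamma$ is bounded on $\cH_0$, uniformly in $T$.

Finally, let $\jmp f\in\C^{\mathcal A}$ be the vector of jumps of $f\in\cH$ at the left endpoints of the arcs $I_a$. Let $\chi_a\in\cH$ be supported in $I_a$, equal to $1$ at the left endpoint, and decreasing linearly to $0$ over a length $1/T$. Then $\|\chi_a\|\leq CT^{-1/2}$. Define $E:\C^{\mathcal A}\to\cH$ by $E(c_a)=\sum c_a\chi_a$. We have $\jmp E=1$, and $1-E\jmp$ is a uniformly bounded projection onto $\cH_0$.

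\subsection{A Fredholm determinant}\label{ssec:fredholm}

\begin{lemma}[Lasota--Yorke inequality]\label{lem:LY}
For all $n\geq1$ and $f\in\cH$,
\begin{gather}
\sum_{v=a_0\cdots a_n}\|w_v\|_\infty[f\circ g_v]_{I_{a_n}}\leq Ce^{-cn}\|f\|,\label{eq:LY0}\\
\|\bL^nf\|\leq(Ce^{-cn}+C_nT^{-\kappa})\|f\|+C_n\|f\|_{L^2}.\label{eq:LY}
\end{gather}
\end{lemma}

\begin{proof}
A change of variables gives $[f\circ g_v]_{I_{a_n}}\leq C|I_v|^\kappa[f]_{I_v}$. By \eqref{eq:weights}, the sum in \eqref{eq:LY0} is at most $Ce^{-cn}\sum_v|I_v|^{1/2}[f]_{I_v}$. The arcs $I_v$ tile the circle, so \eqref{eq:LY0} follows from the Cauchy--Schwarz inequality. To get \eqref{eq:LY}, apply \eqref{eq:product} to each $\bL_vf$ and sum.
\end{proof}

\begin{lemma}\label{lem:fredholm}
There exist $\vartheta<1$ and $r>0$ with the following property. For $T$ large and $z_0\in K$, there is a projection $\Pi$ on $\cH$ such that
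\[
\operatorname{rank}\Pi\leq CT,\qquad \|\Pi f\|\leq C\|f\|_{L^2},\qquad \|(\bL(1-\Pi))^n\|\leq C\vartheta^n
\]
for all $n$ and all $z$ in the disc $\Delta=\{|z-z_0|<r\}$.
\end{lemma}

\begin{proof}
Let $\bL_0$ be the operator at $z_0$. By \eqref{eq:LY}, there are $m$ and $\vartheta_0<1$ such that $\|\bL_0^mf\|^2\leq\vartheta_0^{2m}\|f\|^2+C\|f\|^2_{L^2}$ for large $T$. The Hilbert norm $\|f\|_*^2=\sum_{j<m}\vartheta_0^{-2j}\|\bL_0^jf\|^2$ is uniformly equivalent to $\|f\|^2$, and
\[
\|\bL_0f\|_*^2\leq\vartheta_0^2\|f\|_*^2+C\|f\|_{L^2}^2 .
\]
Take adjoints for this norm, and let $\Pi$ be the spectral projection of $\iota^*\iota$ on $[\delta^2,\infty)$. Its rank is $O(\delta^{-2}T)$ by \eqref{eq:sup}. Moreover $\|\Pi f\|_*\leq\delta^{-1}\|f\|_{L^2}$ and $\|(1-\Pi)f\|_{L^2}\leq\delta\|f\|_*$. Since $\|\bL-\bL_0\|\leq C|z-z_0|$, we get $\|\bL(1-\Pi)\|_*\leq\vartheta<1$ when $\delta$ and $r$ are small.
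\end{proof}

We take $r$ so small that $\Re s\in\cone$ on $\Delta$. For $z\in\Delta$, set
\begin{equation}\label{eq:det}
R_0=(1-\bL(1-\Pi))^{-1},\qquad D(z)=\det\big((1-\bL)R_0\big)=\det(1-\bL\Pi R_0).
\end{equation}
Both are holomorphic on $\Delta$, with $\|R_0\|\leq C$ and $|D|\leq e^{CT}$. The operator $1-\bL$ is Fredholm of index zero, and it is invertible exactly when $D(z)\neq0$.

\subsection{Comparison with the zeta function}\label{ssec:zeta}

\begin{proposition}\label{prop:zeta}
The following statements hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is an entire function $Z$ of finite order on $(\fa^*_\Theta)_\C$ such that $\zeta_\Gamma=e^{H}/Z$ on $\{\Re s\in\cone\}$. Here $H$ is holomorphic, and bounded when $\Re s$ stays in a compact subset of $\cone$.
\item For $T$ large, the poles of $z\mapsto\zeta_\Gamma(s_T(z))$ in $\Delta$ are the zeros of $D$, with the same multiplicities.
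\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma \ref{lem:contraction}, there is $m$ such that words of length $m$ contract by a factor $1/4$. Choose small radii $r_0<\dots<r_m\leq2r_0$. Let $O_a$ be the union of the sets $g_vN_{a_n}(r_n)$ over the words $v=a_0\cdots a_n$ with $a_0=a$ and $n<m$. This is a small connected neighborhood of $\xi(I_a)$, and $g_a\overline{O_b}\subset O_a$ whenever $a\to b$. It is bounded in the affine chart of flags transverse to a fixed point of $\xi(J_a)$.

The formula for $\bL$ makes sense, for every $s$, on the sum $\mathcal O$ of the Bergman spaces of the $O_a$. We call this operator $\bL_{\mathcal O}$. By the theory of holomorphic transfer operators \cite{Rue76,Fri86,BJ08}, it is of trace class, $Z(s,t)=\det(1-t\bL_{\mathcal O})$ is entire, $Z(s):=Z(s,1)$ has finite order, and
\[
\Tr\bL_{\mathcal O}^n=\sum_{|v|=n,\ a_0=a_n}\frac{e^{-s(\lambda(g_v))}}{\det(1-\dd g_v)} .
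\]
The differential is taken at the attracting fixed flag, so $\det(1-\dd g_v)^{-1}=1+O(\ell_v)$. If we replace these factors by $1$ in $-\log Z=\sum_n\frac1n\Tr\bL_{\mathcal O}^n$, we obtain $\log\zeta_\Gamma$, up to finitely many terms $\pm\log(1-e^{-s(\lambda(\gamma))})$; see \S\ref{ssec:coding}. When $\Re s$ lies in a compact subset of $\cone$, these terms are bounded, and the replacement changes the series by at most $C\sum_ve^{-c|v|}\ell_v$. This is finite by \eqref{eq:ell}.

(ii) Composition with $\xi$ defines a bounded map $\mathsf r:\mathcal O\to\cH$ by Lemma \ref{lem:sobolev}, and $\mathsf r\bL_{\mathcal O}=\bL\mathsf r$. Its range is dense, because $\xi^k$ embeds $I_a$ as a $C^1$ arc in an affine chart, so that polynomials in $\xi^k$ are dense in $C^1(I_a)$. If $\mathsf rh=0$, then $|h\circ g_v|\leq C\ell_v\|h\|_{\mathcal O}$ on $O_{a_n}$ for $n\geq1$. By Lemma \ref{lem:contraction} and \eqref{eq:ell}, we get $\|\bL_{\mathcal O}^nh\|\leq C_Te^{-cn}\|h\|$. After increasing $\vartheta<1$, we may thus assume that $\bL_{\mathcal O}$ has spectral radius at most $\vartheta$ on $\ker\mathsf r$.

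Outside the disc of radius $\vartheta$, both operators have discrete spectrum of finite multiplicity, and $\mathsf r$ intertwines their spectral projections. The induced map between generalized eigenspaces is onto by density, and injective by the bound on $\ker\mathsf r$. So the algebraic multiplicities agree. Let
\[
D(z,t)=\det\big((1-t\bL)(1-t\bL(1-\Pi))^{-1}\big),\qquad |t|<1/\vartheta .
\]
By the Weinstein--Aronszajn formula \cite[\S IV.6]{Kat76}, for each $z$ the functions $D(z,\cdot)$ and $Z(s_T(z),\cdot)$ have the same zeros in this disc, with the same multiplicities. By Weierstrass preparation, their quotient is holomorphic and nonvanishing in $(z,t)$. It remains to take $t=1$.
\end{proof}

\begin{remark}\label{rem:resonances}
For a Hitchin representation, $\sigma_{\mathrm{RS}}^{(d_s)}$ is the zero set of the dynamical determinant on $d_s$-forms of \cite{GLW26}. Its logarithm is a series of the same type as $\log Z$, with factors $\Tr(\Lambda^{d_s}P_\gamma)/|\det(1-P_\gamma)|$, where the Poincar\'e map $P_\gamma$ has eigenvalues $e^{\alpha(\lambda(\gamma))}$, $\alpha$ a root. For $\gamma=g_v$ these factors are again $1+O(\ell_v)$. Hence $\sigma_{\mathrm{RS}}^{(d_s)}$ is the polar set of $\zeta_\Gamma$ in $\{\Re s\in\cone\}$.
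\end{remark}

\subsection{Quantization}\label{ssec:quantization}

Let $\sS$ be the space of measurable functions $q(x,\eta)$ on $\T\times\R$ that vanish for $|\eta|$ large and are smooth in $\eta$, with all $\eta$-derivatives bounded. Let $\sS^\kappa$ be the subspace where $q$ and these derivatives are $\kappa$-H\"older in $x$, uniformly in $\eta$. The action \eqref{eq:action} preserves both spaces. Define
\[
\Op(q)f(x)=\int_\T k_q(x,x')f(x')\,\dd x',\qquad k_q(x,x')=\frac1{2\pi}\sum_{\nu\in\Z}q(x',\nu/T)e^{i\nu(x-x')} .
\]
Note that $\Op(q)A=\Op(Aq)$ for a bounded function $A(x)$. Put $u=T(x-x')$ with $|x-x'|\leq\pi$. By Poisson summation,
\begin{equation}\label{eq:kernel}
k_q(x,x')=T\check q(x',u)+O(T^{-\infty}),\qquad \check q(x',u)=\frac1{2\pi}\int q(x',\eta)e^{i\eta u}\dd\eta=O(\langle u\rangle^{-\infty}),
\end{equation}
and the same holds after differentiation in $x$. By Schur's test, a kernel $k$ with
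\begin{equation}\label{eq:schur}
|k|+T^{-1}|\partial_xk|\leq\delta\, T\langle u\rangle^{-2}
\end{equation}
defines an operator $L^2\to\cH_0$ of norm $O(\delta)$. So $\Op(q):L^2\to\cH_0$ is uniformly bounded. It has rank $O(T)$. If $q$ is supported in $\{|\eta|\leq M\}$, then $\|f\|\leq C_M\|f\|_{L^2}$ on its range. Finally, by Parseval's identity,
\begin{equation}\label{eq:HS}
\|\iota\Op(q)\|_{\HS}^2=\frac T{2\pi}\big(\|q\|_{L^2}^2+o(1)\big).
\end{equation}
Adjoints of the operators $\Op(q)$ are always taken in $L^2$.

\begin{lemma}\label{lem:calculus}
Let $q,q_1\in\sS^\kappa$, $A\in H^\sigma(\T)$ and $\gamma\in\Gamma$. As operators $L^2\to\cH$,
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Op(q)\Op(q_1)^*=\Op(q\bar q_1)+O(T^{-\kappa})$;
\item $A\Op(q)=\Op(Aq)+O(T^{-\kappa})$;
\item $U_\gamma\Op(q)=\Op(q\circ\gamma)U_\gamma+O(T^{-\kappa})$.
\end{enumerate}
The bounds are uniform over bounded families of symbols with a common compact support.
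\end{lemma}

\begin{proof}
(i) The kernel of the product is $\int k_q(x,x'')\overline{k_{q_1}(x',x'')}\,\dd x''$. Replacing $q(x'',\cdot)$ and $q_1(x'',\cdot)$ by $q(x',\cdot)$ and $q_1(x',\cdot)$ gives $k_{q\bar q_1}(x,x')$. By \eqref{eq:kernel}, the error satisfies \eqref{eq:schur} with $\delta=CT^{-\kappa}$.

(ii) Let $A_T$ be a mollification of $A$ at scale $1/T$. Then $\|A-A_T\|_\infty\leq CT^{-\kappa}$, $\|A-A_T\|_{H^\sigma}\leq C$ and $|A_T'|\leq CT^{1-\kappa}$. By \eqref{eq:product}, multiplication by $A-A_T$ has norm $O(T^{-\kappa})$ on $\cH$, and the same holds on $L^2$. The commutator $[A_T,\Op(q)]$ has kernel $(A_T(x)-A_T(x'))k_q(x,x')$, which satisfies \eqref{eq:schur} with $\delta=CT^{-\kappa}$.

(iii) Write $U_\gamma=AV$, with $A\in H^\sigma$ and $Vf=e^{-iT\theta_\gamma}f\circ\gamma$. By (ii), it suffices to treat $V$. The kernel of $V\Op(q)V^{-1}$ is
\[
e^{-iT(\theta_\gamma(x)-\theta_\gamma(x'))}\,k_q(\gamma x,\gamma x')\,\gamma'(x').
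\]
We have $T(\gamma x-\gamma x')=\gamma'(x')u+O(T^{-\kappa}|u|^{1+\kappa})$ and $\gamma'(x)=\gamma'(x')+O(T^{-\kappa}|u|^\kappa)$, and likewise for $\theta_\gamma$. Up to an error satisfying \eqref{eq:schur} with $\delta=CT^{-\kappa}$, the kernel is therefore
\[
Te^{-i\theta_\gamma'(x')u}\,\check q(\gamma x',\gamma'(x')u)\,\gamma'(x')=\frac T{2\pi}\int q(\gamma(x',\eta))e^{i\eta u}\,\dd\eta .
\]
By \eqref{eq:kernel}, this is $k_{q\circ\gamma}+O(T^{-\infty})$.
\end{proof}

Fix a real $\phi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, let $\phi_M(\eta)=\phi(\eta/M)$, and set
\[
\Phi_M=E\jmp+\Op(\phi_M)(1-E\jmp):\cH\to\cH .
\]
Then $1-\Phi_M=(1-\Op(\phi_M))(1-E\jmp)$ is bounded on $\cH$ uniformly in $M$, and it has norm $O(M^{-\sigma})$ from $\cH$ to $L^2$. By \eqref{eq:LY}, for each $n$ and all sufficiently large $M$ and $T$,
\begin{equation}\label{eq:cutoff}
\|\bL^n(1-\Phi_M)\|\leq Ce^{-cn}.
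\end{equation}

\section{Resonance-free regions}\label{sec:free}

\subsection{Statement}

The aim of this section is the following estimate, which holds on both sides of the critical line.

\begin{theorem}[Resolvent estimate]\label{thm:resolvent}
There is $C_0>0$ such that, for $T$ large and $z\in K$ with $|\Re z|\geq C_0T^{-\kappa}$, the operator $1-\bL$ is invertible on $\cH$. Its inverse $R$ satisfies
\[
\|\iota R\|_{\HS}\leq CT^{1/2}/|\Re z| .
\]
\end{theorem}

We argue by duality. In this section $u$ denotes a continuous linear functional on $\cH$, and
\[
e=u\circ(1-\bL),\qquad e_\gamma=u\circ(U_\gamma-1)|_{\cH_0}\quad(\gamma\in\Gamma).
\]

\subsection{Three estimates}

The first lemma passes from the transfer operator to the group. It is here that the boundaries of the Markov partition are removed from the problem.

\begin{lemma}\label{lem:gluing}
Suppose that $|e(f)|\leq\beta\|f\|_\infty$ for all $f\in\cH$. Then $\|e_\gamma\|\leq C_\gamma\beta T^{1/2}$ for all $\gamma\in\Gamma$.
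\end{lemma}

\begin{proof}
Let $f\in\cH_0$. We have $f=\sum_{|v|=0}\bL_vf$ and
\[
u(\bL_vf)=e(\bL_vf)+\sum_bu(\bL_{vb}f).
\]
By Lemmas \ref{lem:contraction} and \ref{lem:sobolev} and by \eqref{eq:weights}, $\|w_v\|_{H^\sigma(I_{a_n})}\leq C_Te^{-c|v|}$. The functions $f\circ g_v$ are bounded in the algebra $H^\sigma(I_{a_n})$. So, for fixed $T$ and $f$, the norm $\|\bL_vf\|$ decays exponentially in $|v|$. Apply the identity above repeatedly to the words of $\mathcal U_\gamma$. By Lemma \ref{lem:matching}, the remainder tends to zero, and we obtain the absolutely convergent expansion
\begin{equation}\label{eq:expansion}
u(f)=\sum_{v\in\mathcal M_\gamma}u(\bL_vf)+\sum_{v\in\mathcal U_\gamma}e(\bL_vf).
\end{equation}
If $v$ is $\gamma$-matched with $v'$, then $\bL_vU_\gamma f=\bL_{v'}f$. Write \eqref{eq:expansion} for $(\gamma,U_\gamma f)$ and for $(\gamma^{-1},f)$, and subtract. The matched words cancel, so
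\[
e_\gamma(f)=\sum_{v\in\mathcal U_\gamma}e(\bL_vU_\gamma f)-\sum_{v\in\mathcal U_{\gamma^{-1}}}e(\bL_vf).
\]
By \eqref{eq:weights} and Lemma \ref{lem:matching}, this is at most $C_\gamma\beta\|f\|_\infty$ in modulus. We conclude by \eqref{eq:sup}.
\end{proof}

The second lemma shows that $u$ is controlled by its frequencies of size $O(T)$.

\begin{lemma}\label{lem:low}
There is $M$ such that $\|u\|\leq C\|u\circ\Op(\phi_M)\|_{L^2}+C\|e\|$ for $T$ large.
\end{lemma}

\begin{proof}
We first remove the jumps. Given $a$, let $b$ be the letter such that $I_{ab}$ contains the left endpoint of $I_a$. The function $\bL\chi_a=U_{g_a}\chi_a$ has a single jump. It is located at the left endpoint of $I_b$, and its size is the value of $w_{ab}$ there. So the matrix $\mathcal J=\jmp\bL E$ satisfies $\|\mathcal J^n\|\leq C\max_{|v|=n}\|w_v\|_\infty\leq Ce^{-cn}$. For $f\in\cH$, let $h=E(1-\mathcal J)^{-1}\jmp f$. Then $\|h\|\leq C\|f\|$ and $f-(1-\bL)h\in\cH_0$. Consequently
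\[
\|u\|\leq C\|u|_{\cH_0}\|+C\|e\| .
\]
For $f\in\cH_0$ we have $\Phi_Mf=\Op(\phi_M)f$, and
\[
u(f)=u(\Op(\phi_M)f)+u(\bL^n(1-\Phi_M)f)+\sum_{j<n}e(\bL^j(1-\Phi_M)f).
\]
By \eqref{eq:cutoff}, $\|u|_{\cH_0}\|\leq\|u\circ\Op(\phi_M)\|_{L^2}+Ce^{-cn}\|u\|+C_n\|e\|$. It suffices to fix $n$ large.
\end{proof}

The third lemma is where the critical line appears.

\begin{lemma}\label{lem:wigner}
For every $M$, there is a finite set $\Sigma\subset\Gamma$ such that
\[
|\eps|\,\|u\circ\Op(\phi_M)\|_{L^2}^2\leq C_M\,\cE,\qquad\text{where}\quad\cE:=T^{-\kappa}\|u\|^2+\|u\|\max_{\gamma\in\Sigma}\|e_\gamma\| .
\]
\end{lemma}

\begin{proof}
The proof uses finitely many elements of $\Gamma$, which form the set $\Sigma$, and a bounded family of symbols in $\sS^\kappa$, supported in some strip $\{|\eta|\leq M'\}$. None of these depends on $u$ or $T$.

\emph{Step 1: the Wigner distribution.} Write $u\circ\Op(\phi_{M'})=\langle\cdot,w\rangle_{L^2}$, so that $\|w\|_{L^2}\leq C\|u\|$. Define the linear functional $W(q)=\langle\Op(q)w,w\rangle_{L^2}$. Since $\Op(q)=\Op(\phi_{M'})\Op(q)$, Lemma \ref{lem:calculus}(i) gives
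\begin{equation}\label{eq:positivity}
\|u\circ\Op(q)\|_{L^2}^2=\|\Op(q)^*w\|_{L^2}^2=W(|q|^2)+O(\cE).
\end{equation}
By Lemma \ref{lem:calculus}(iii),
\[
u\circ\Op(q)+e_\gamma\circ\Op(q)=u\circ\Op(q\circ\gamma)U_\gamma+O(T^{-\kappa}\|u\|).
\]
The operator $\Op(q\circ\gamma)U_\gamma$ is a unitary operator followed by $\Op(e^{-z\varphi(B(\gamma,\cdot))}q\circ\gamma)$. Take squared norms and use \eqref{eq:positivity}. We obtain
\begin{equation}\label{eq:twist}
W(q)=W\big(e^{-2\eps\varphi(B(\gamma,\cdot))}\,q\circ\gamma\big)+O(\cE),\qquad\gamma\in\Sigma,
\end{equation}
first when $q$ is the squared modulus of a symbol. The general case follows by polarization, writing $q=q\bar q_1$ with $q_1=1$ on the support of $q$.

\emph{Step 2: lifting to the flow space.} Consider compactly supported functions $P(x,\eta,t)$ that are smooth in $(\eta,t)$, with all these derivatives $\kappa$-H\"older in $x$. The action \eqref{eq:flowspace} preserves this class. Set
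\[
\widetilde W(P)=\int_\R e^{2\eps t}\,W(P(\cdot,\cdot,t))\,\dd t .
\]
A change of variables in $t$ turns \eqref{eq:twist} into $\widetilde W(P\circ\gamma)=\widetilde W(P)+O(\cE)$.

The action is proper and cocompact. So there is a real smooth compactly supported $\chi_0$ with $\sum_\gamma\chi_0^2\circ\gamma>0$. The function $\chi=\chi_0(\sum_\gamma\chi_0^2\circ\gamma)^{-1/2}$ belongs to our class and satisfies $\sum_\gamma\chi^2\circ\gamma=1$. Write $P^\Gamma=\sum_\gamma P\circ\gamma$. Decompose $P$ as the finite sum $\sum_\gamma P\cdot(\chi^2\circ\gamma^{-1})$, and compose each term with $\gamma$. This gives
\begin{equation}\label{eq:folding}
\widetilde W(P)=\widetilde W(\chi^2P^\Gamma)+O(\cE).
\end{equation}

\emph{Step 3: conclusion.} First take $P=\partial_t(\chi^2)$. Then $P^\Gamma=0$, and integration by parts gives $\widetilde W(P)=-2\eps\widetilde W(\chi^2)$. By \eqref{eq:folding},
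\[
|\eps|\,|\widetilde W(\chi^2)|\leq C\cE .
\]
Next take $P=\phi_M(\eta)^2\phi(t)^2$, and let $C_1=1+\sup P^\Gamma$. The function $\chi^2(C_1-P^\Gamma)$ is the square of a real function in our class. By \eqref{eq:positivity}, the real part of its image under $\widetilde W$ is at least $-C\cE$. Using \eqref{eq:positivity} and \eqref{eq:folding} again, we find
\[
c\,\|u\circ\Op(\phi_M)\|_{L^2}^2\leq\Re\widetilde W(P)+C\cE\leq C_1|\widetilde W(\chi^2)|+C\cE .
\]
Since $\eps$ is bounded, the lemma follows.
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:resolvent}]
Suppose that $|e(f)|\leq\beta\|f\|_\infty$ for all $f$. Then $\|e\|\leq C\beta T^{1/2}$, and the three lemmas give
\[
\|u\|^2\leq C\beta^2T+C|\eps|^{-1}\big(T^{-\kappa}\|u\|^2+\beta T^{1/2}\|u\|\big).
\]
If $|\eps|\geq C_0T^{-\kappa}$ with $C_0$ large, it follows that $\|u\|\leq C\beta T^{1/2}/|\eps|$. With $\beta=0$, this shows that the transpose of $1-\bL$ is injective. As $1-\bL$ is Fredholm of index zero, it is invertible. Now take $u=\delta_x\circ R$, where $\delta_x$ is evaluation at $x$. Then $e=\delta_x$ and we may take $\beta=1$. Therefore
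\[
\|\iota R\|_{\HS}^2=\int_\T\|\delta_x\circ R\|^2\,\dd x\leq CT/\eps^2 .\qedhere
\]
\end{proof}

\section{Weyl law}\label{sec:weyl}

\subsection{Statement}

Fix $z_0\in i\R$. Take $K$ to be a neighborhood of $z_0$, and let $\Delta\subset K$, $\Pi$, $R_0$ and $D$ be as in \S\ref{ssec:fredholm}.

\begin{theorem}[Local Weyl law]\label{thm:weyl}
Let $\psi$ be smooth and compactly supported in $\{t\in\R:it\in\Delta\}$. As $T\to+\infty$,
\[
\frac1T\sum_{z\in\Delta,\ D(z)=0}\psi(\Im z)\longrightarrow\frac{V_k(\varphi)}{4\pi^2}\int_\R\psi(t)\,\dd t .
\]
\end{theorem}

We will compute the jump of $D'/D$ across the imaginary axis. The main step is to find the limit of the diagonal of the resolvent on each side.

\subsection{The diagonal of the resolvent}

For a finite rank operator $Y:L^2\to\cH$, let $\ntr(Y)=\frac{2\pi}T\Tr(\iota Y)$. We write $Y\approx Y'$ if $\|Y-Y'\|_{\HS}=o(T^{1/2})$. The errors in Lemma \ref{lem:calculus} have rank $O(T)$, so they are $\approx0$.

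For $q\in\sS$, $\gamma\neq1$ and $j\geq1$, we have
\begin{equation}\label{eq:traces}
\ntr(\Op(q))\to\int q\,\dd x\,\dd\eta,\qquad \ntr(U_\gamma\Op(q))\to0,\qquad \ntr(\bL^j\Op(q))\to0 .
\end{equation}
The first limit is a Riemann sum. By \eqref{eq:kernel}, the second quantity is at most $C\int\langle T\operatorname{dist}(\gamma x,x)\rangle^{-2}\dd x$, and $\gamma$ has only two fixed points. The third is handled in the same way, since $g_v\neq1$ for $|v|\geq1$.

\begin{lemma}\label{lem:diagonal}
Fix $z\in K$ with $\eps=\Re z\neq0$. For $q\in\sS$, as $T\to+\infty$,
\[
\ntr(R\Op(q))\longrightarrow
\begin{cases}
\int_{\T\times\R}q\,\dd x\,\dd\eta&\text{if }\eps>0,\\[2pt]
\int_{(\T\times\R)\setminus\Omega}q\,\dd x\,\dd\eta&\text{if }\eps<0 .
\end{cases}
\]
\end{lemma}

\begin{proof}
We consider symbols supported in a fixed strip $\{|\eta|\leq M\}$ containing $\Omega$. In this proof, constants may depend on $z$ and $M$. By Theorem \ref{thm:resolvent},
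\begin{equation}\label{eq:CS}
|\ntr(RY)|\leq CT^{-1/2}\|Y\|_{\HS}.
\end{equation}
With \eqref{eq:HS}, this gives $\limsup|\ntr(R\Op(q))|\leq C\|q\|_{L^2}$. We may therefore approximate $q$ in $L^2$. We will also use the following consequence of Lemma \ref{lem:calculus}(iii). If $Y$ is a finite sum $\sum U_{\gamma_i}\Op(q_i)$, with $q_i\in\sS^\kappa$ and each $q_i\circ\gamma_i$ supported in $\{|\eta|\leq M'\}$, then
\begin{equation}\label{eq:band}
\|Y\|_{\HS}\leq C_{M'}\|\iota Y\|_{\HS}+o(T^{1/2}).
\end{equation}
Let $N$ be a large integer. Below, $v=a_0\cdots a_N$ runs over words of length $N$. We let $T\to\infty$ first and $N\to\infty$ last.

\emph{Case 1: $\eps>0$.} By density, we may take $q=\sum_vq_v$, with $q_v$ smooth and compactly supported in the interior of $I_v\times[-M,M]$. By Lemma \ref{lem:calculus}(ii), $\Op(q_v)\approx\chi\Op(q_v)$ for a cutoff $0\leq\chi\leq1$ supported in the interior of $I_v$. Hence
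\[
\bL^N\Op(q)\approx Y:=\sum_vU_{g_v}\Op(q_v).
\]
The terms of $\iota Y$ are orthogonal for the Hilbert--Schmidt product, since they act on functions on disjoint arcs. On functions supported in $I_v$, the operator $U_{g_v}$ has $L^2$ norm at most $Ce^{-cN}$, by \eqref{eq:distortion} and because $\eps>0$. By \eqref{eq:attractor}, we can use \eqref{eq:band} with $M'$ independent of $N$. So
\[
\limsup T^{-1/2}\|Y\|_{\HS}\leq Ce^{-cN}\|q\|_{L^2}.
\]
Since $R=\sum_{j<N}\bL^j+R\bL^N$, we deduce from \eqref{eq:traces} and \eqref{eq:CS} that
\[
\limsup\Big|\ntr(R\Op(q))-\int q\Big|\leq Ce^{-cN}\|q\|_{L^2}.
\]
By density this holds for every $q$, and we let $N\to\infty$.

\emph{Case 2: $\eps<0$, symbols supported in $\Omega$.} Here we propagate backwards. The rectangles $I_{a_N}\times J_v$ tile $\Omega$. So we may take $q=\sum_vq_v$, with $q_v$ smooth and compactly supported in the interior of $I_{a_N}\times J_v$. Let
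\[
Y=\sum_vU_{g_v^{-1}}\Op(q_v).
\]
After inserting a cutoff as in Case 1, the term indexed by $v$ takes values in functions supported in the interior of $I_v$. Therefore, for $0\leq j\leq N$,
\[
\bL^jY\approx\sum_vU_{g_{a_j\cdots a_N}^{-1}}\Op(q_v).
\]
In particular $\bL^NY\approx\Op(q)$, and $\ntr(\bL^jY)\to0$ for $j<N$ by \eqref{eq:traces}. Since $R\bL^N=R-\sum_{j<N}\bL^j$, we get $\ntr(R\Op(q))=\ntr(RY)+o(1)$.

The symbols $q_v\circ g_v^{-1}$ are supported in $\Omega$, so \eqref{eq:band} applies with $M'=M$. With the cutoffs, the terms of $\iota Y$ have orthogonal ranges. On functions supported in $I_{a_N}$, the operator $U_{g_v^{-1}}$ has $L^2$ norm at most $Ce^{-cN}$, now because $\eps<0$. By \eqref{eq:CS},
\[
\limsup|\ntr(R\Op(q))|\leq Ce^{-cN}\|q\|_{L^2}.
\]

\emph{Case 3: $\eps<0$, symbols supported outside $\Omega$.} We may take $q$ smooth and compactly supported in the interior of $(I_b\times\R)\setminus\Omega$, for some letter $b$. Choose $q_1$ of the same kind, equal to $1$ on the support of $q$. Constants may now depend on $q$ and $q_1$. We claim that, for $N$ large,
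\begin{equation}\label{eq:nontrapped}
\|\Op(q_1)^*\iota\bL^N\|_{\cH\to L^2}\leq Ce^{-cN}+C_NT^{-\kappa}.
\end{equation}
The function $\Op(q_1)^*\bL_vf$ is supported in a fixed compact subset of the interior of $I_b$. By \eqref{eq:kernel}, the words with $a_N\neq b$ contribute $O(T^{-\infty})$. If $a_N=b$, its value at $x$ is
\[
\int\overline{k_{q_1}(x',x)}\,w_v(x')\big(f(g_vx')-f(g_vx)\big)\dd x'+f(g_vx)\int\overline{k_{q_1}(x',x)}\,w_v(x')\,\dd x' .
\]
We have $\int|k_{q_1}(x',x)|\dd x'\leq C$ and $|k_{q_1}(x',x)|\leq CT^{-2\sigma}|x-x'|^{-1-2\sigma}$. By the Cauchy--Schwarz inequality, the first term has $L^2$ norm at most $C\|w_v\|_\infty[f\circ g_v]_{I_b}$. By \eqref{eq:LY0}, these norms add up to at most $Ce^{-cN}\|f\|$. In the second term, linearizing $\theta_{g_v}$ at $x$ shows that the integral equals
\[
w_v(x)\,\overline{q_1(x,-\theta'_{g_v}(x))}+O_N(T^{-\kappa}).
\]
The point $(x,-\theta_{g_v}'(x))=g_v^{-1}(g_vx,0)$ is within $Ce^{-cN}$ of $\Omega$, by \eqref{eq:attractor}. So $q_1$ vanishes there when $N$ is large. This proves \eqref{eq:nontrapped}.

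By Lemma \ref{lem:calculus}(i), $\Op(q)\approx\Op(q)\Op(q_1)^*$. Writing $R=\sum_{j<N}\bL^j+\bL^NR$ and using \eqref{eq:traces}, we obtain
\[
\ntr(R\Op(q))=\int q+\frac{2\pi}T\Tr\big(\Op(q_1)^*\iota\bL^NR\Op(q)\big)+o(1).
\]
Apply Lemma \ref{lem:fredholm} with a disc containing $z$. We have $R-R_0=R_0\bL\Pi R$, and $\|\Pi R\|_{\HS}\leq C\|\iota R\|_{\HS}$. Since $\Pi$ has rank $O(T)$, Theorem \ref{thm:resolvent} gives
\begin{equation}\label{eq:RR0}
\|R-R_0\|_{\HS}\leq CT^{1/2}/|\eps|,\qquad\|R-R_0\|_{\Tr}\leq CT/|\eps| ,
\end{equation}
uniformly on the part of the disc where $|\eps|\geq C_0T^{-\kappa}$. Hence $\|R\Op(q)\|_{\Tr}\leq CT$. By \eqref{eq:nontrapped}, letting $N\to\infty$, we get $\ntr(R\Op(q))\to\int q$.

For each $N$, sums of symbols as in Cases 2 and 3 are dense in $L^2(\{|\eta|\leq M\})$, because the boundaries of the rectangles have measure zero. This proves the lemma for $\eps<0$.
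\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
\emph{Step 1: the logarithmic derivative.} Fix $n$, and fix $M$ so large that \eqref{eq:cutoff} holds and $\phi_M=1$ on $\Omega$. We work on $\Delta_T=\{z\in\Delta:|\Re z|\geq C_0T^{-\kappa}\}$. We write $\equiv$ for equality up to a function that is holomorphic on all of $\Delta$ and bounded there by $C_nT$.

Differentiate \eqref{eq:det}, using $\partial_z\bL=-\bL\tau$ and $R-R_0=R\bL\Pi R_0$. We find
\[
\frac{D'}D=\Tr\big(\bL\tau(R-R_0)\big)+\Tr(\bL\tau\Pi R_0)\equiv\Tr\big(\bL\tau(R-R_0)\big).
\]
The operator $(1-\bL^n)(R-R_0)=\sum_{j=1}^n\bL^j\Pi R_0$ is holomorphic on $\Delta$, with trace norm at most $C_nT$. So $D'/D\equiv\Tr(\bL\tau\bL^n(R-R_0))$. Now split $\bL^n=\bL^n\Phi_M+\bL^n(1-\Phi_M)$, and note that $\Tr(\bL\tau\bL^n\Phi_MR_0)\equiv0$. By \eqref{eq:cutoff} and \eqref{eq:RR0},
\begin{equation}\label{eq:logder}
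\frac{D'}D\equiv m_T+O\Big(\frac{e^{-cn}T}{|\eps|}\Big),\qquad m_T:=\Tr(\bL\tau\bL^n\Phi_MR),\qquad |m_T|\leq\frac{C_nT}{|\eps|}.
\end{equation}
The implied constant in the $O(\cdot)$ term does not depend on $n$.

\emph{Step 2: the limit of $m_T$.} Fix $z\in\Delta$ with $\eps\neq0$. The operator $\Phi_M-\Op(\phi_M)\iota$ has bounded rank and norm, and $\|R\|=O(T^{1/2})$ by \eqref{eq:RR0}. Hence
\[
\frac{2\pi}Tm_T=\ntr\big(R\bL\tau\bL^n\Op(\phi_M)\big)+o(1).
\]
Define $\tau_n=\tau\circ g_v^{-1}$ on each $I_v$ with $|v|=n$. Then $\tau\bL^n\Op(q)\approx\bL^n\Op(\tau_nq)$ for $q\in\sS$. Indeed, this follows from Lemma \ref{lem:calculus}(ii) when $q$ is smooth and supported over the interior of some $I_v$, and in general by \eqref{eq:HS} and density. Since $R\bL^{n+1}=R-\sum_{j\leq n}\bL^j$, we obtain from \eqref{eq:traces}
\[
\frac{2\pi}Tm_T=\ntr\big(R\Op(\tau_n\phi_M)\big)-\int\tau_n\phi_M\,\dd x\,\dd\eta+o(1).
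\]
On $\Omega$ we have $\tau_n=\tau\circ F^n$, and $F$ preserves the Lebesgue measure. By Lemma \ref{lem:diagonal} and \eqref{eq:volume},
\begin{equation}\label{eq:jump}
\frac{m_T}T\longrightarrow0\quad\text{if }\eps>0,\qquad\qquad\frac{m_T}T\longrightarrow-\frac{V_k(\varphi)}{2\pi}\quad\text{if }\eps<0 .
\end{equation}

\emph{Step 3: counting zeros.} We have $|D|\leq e^{CT}$ on $\Delta$. On $\Delta_T$, we also have $|D|^{-1}=|\det(1+\bL\Pi R)|\leq e^{CT/|\eps|}$. So the subharmonic functions $T^{-1}\log|D|$ are bounded in $L^1_{\mathrm{loc}}(\Delta)$. It follows that, on compact subsets of $\Delta$, the function $D$ has $O(T)$ zeros and $D'/D$ has $L^1$ norm $O(T)$.

Let $\widetilde\psi(\eps+it)=\phi(\eps/\delta)(\psi(t)-i\eps\psi'(t))$, with $\delta$ so small that $\widetilde\psi$ is compactly supported in $\Delta$. Then $\bar\partial\widetilde\psi=O(|\eps|)$. By Theorem \ref{thm:resolvent}, $D$ has no zeros in $\Delta_T$. Therefore
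\[
\sum_{D(z)=0}\psi(\Im z)=\sum_{D(z)=0}\widetilde\psi(z)+o(T)=-\frac1\pi\int_{\Delta_T}\bar\partial\widetilde\psi\,\frac{D'}D\,\dd\eps\,\dd t+o(T).
\]
Here we used $\bar\partial(D'/D)=\pi\sum_{D(z)=0}\delta_z$, and the fact that $\Delta\setminus\Delta_T$ contributes $O(T^{1-\kappa})$ to the integral.

Now insert \eqref{eq:logder}. The holomorphic term integrates to zero over $\Delta$, and so to $o(T)$ over $\Delta_T$. The error term contributes $O(e^{-cn}T)$. By \eqref{eq:jump} and dominated convergence, the contribution of $m_T$, divided by $T$, tends to
\[
\frac{V_k(\varphi)}{2\pi^2}\int_{\eps<0}\bar\partial\widetilde\psi\,\dd\eps\,\dd t=\frac{V_k(\varphi)}{4\pi^2}\int_\R\psi(t)\,\dd t .
\]
Letting $T\to\infty$ and then $n\to\infty$ proves the theorem.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:transverse}]
The Euler product converges absolutely for $\Re z\geq A$, with $A$ independent of $T$. So the poles in question lie in a fixed compact set $K$. By Proposition \ref{prop:zeta}(ii) and Theorem \ref{thm:resolvent}, they satisfy $|\Re z|<C_0T^{-\kappa}$. By Theorem \ref{thm:weyl} and a partition of unity, the counting measure of their imaginary parts, divided by $T$, converges locally to $V_k(\varphi)/(4\pi^2)$ times the Lebesgue measure. This gives the count in $[t_1,t_2]$.
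\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varphi=\omega_k$ in Theorem \ref{thm:transverse}. The function considered there is then $\zeta_k(iT+z)$. This gives the first part of (ii), and the second part follows by summation. It also gives (i) for $\Im z$ large and positive, and for $\Im z$ large and negative by complex conjugation. By Proposition \ref{prop:zeta}(i), only finitely many other poles remain, and we absorb them in the constant $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
For $A$ large, the left-hand side equals
\[
-\frac1{2\pi i}\int_{\Re z=A}\frac{\zeta_k'(z)}{\zeta_k(z)}\,\widehat\psi(z)e^{tz}\,\dd z .
\]
By Theorem \ref{thm:main}(i), the line $\Re z=-\eps_1$ is at positive distance from the zeros of $z\mapsto Z(\frac12\alpha_k+z\omega_k)$. By Proposition \ref{prop:zeta}(i) and Hadamard factorization, $\zeta_k'/\zeta_k$ is polynomially bounded on this line, and on a sequence of horizontal segments that cross the strip and tend to $\pm i\infty$. Since $\widehat\psi$ decays rapidly in vertical strips, we can move the contour to $\Re z=-\eps_1$. The residues give the stated sum, which converges absolutely by the Weyl law. Only finitely many of its terms have $\Re z>\eps$, and this gives the last assertion.
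\end{proof}

\begin{thebibliography}{GGKW17}

\bibitem[AF91]{AF91} R.~Adler and L.~Flatto. Geodesic flows, interval maps, and symbolic dynamics. \emph{Bull. Amer. Math. Soc.}, 25:229--334, 1991.

\bibitem[AK19]{AK19} A.~Abrams and S.~Katok. Adler and Flatto revisited: cross-sections for geodesic flow on compact surfaces of constant negative curvature. \emph{Studia Math.}, 246:167--202, 2019.

\bibitem[AZ07]{AZ07} N.~Anantharaman and S.~Zelditch. Patterson--Sullivan distributions and quantum ergodicity. \emph{Ann. Henri Poincar\'e}, 8:361--426, 2007.

\bibitem[BCLS18]{BCLS18} M.~Bridgeman, R.~Canary, F.~Labourie, and A.~Sambarino. Simple root flows for Hitchin representations. \emph{Geom. Dedicata}, 192:57--86, 2018.

\bibitem[BJ08]{BJ08} O.~Bandtlow and O.~Jenkinson. Explicit eigenvalue estimates for transfer operators acting on spaces of holomorphic functions. \emph{Adv. Math.}, 218:902--925, 2008.

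\bibitem[BPS19]{BPS19} J.~Bochi, R.~Potrie, and A.~Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.}, 21:3343--3414, 2019.

\bibitem[BS79]{BS79} R.~Bowen and C.~Series. Markov maps associated with Fuchsian groups. \emph{Publ. Math. IH\'ES}, 50:153--170, 1979.

\bibitem[CG21]{CG21} M.~Ceki\'c and C.~Guillarmou. First band of Ruelle resonances for contact Anosov flows in dimension 3. \emph{Commun. Math. Phys.}, 386, 2021.

\bibitem[CS24]{CS24} M.~Chow and P.~Sarkar. Exponential prime orbit theorems for Anosov subgroups. Preprint, arXiv:2408.11274.

\bibitem[DMS25]{DMS25} B.~Delarue, D.~Monclair, and A.~Sanders. Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing. \emph{Geom. Funct. Anal.}, 35:673--735, 2025.

\bibitem[Dya16]{Dya16} S.~Dyatlov. Spectral gaps for normally hyperbolic trapping. \emph{Ann. Inst. Fourier}, 66:55--82, 2016.

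\bibitem[Fri86]{Fri86} D.~Fried. The zeta functions of Ruelle and Selberg. I. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 19:491--517, 1986.

\bibitem[FT17]{FT17} F.~Faure and M.~Tsujii. The semiclassical zeta function for geodesic flows on negatively curved manifolds. \emph{Invent. Math.}, 208:851--998, 2017.

\bibitem[GGKW17]{GGKW17} F.~Gu\'eritaud, O.~Guichard, F.~Kassel, and A.~Wienhard. Anosov representations and proper actions. \emph{Geom. Topol.}, 21:485--584, 2017.

\bibitem[GLW26]{GLW26} Y.~Guedes Bonthonneau, T.~Lefeuvre, and T.~Weich. The spectrum of Anosov representations. Preprint, arXiv:2603.24519, 2026.

\bibitem[Hit92]{Hit92} N.~Hitchin. Lie groups and Teichm\"uller space. \emph{Topology}, 31:449--473, 1992.

\bibitem[JN12]{JN12} D.~Jakobson and F.~Naud. On the critical line of convex co-compact hyperbolic surfaces. \emph{Geom. Funct. Anal.}, 22:352--368, 2012.

\bibitem[JT25]{JT25} L.~Jin and Z.~Tao. Counting Pollicott--Ruelle resonances for Axiom A flows. \emph{Commun. Math. Phys.}, 406, Paper No.~26, 2025.

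\bibitem[Kat76]{Kat76} T.~Kato. \emph{Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem[Lab06]{Lab06} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165:51--114, 2006.

\bibitem[Lab07]{Lab07} F.~Labourie. Cross ratios, surface groups, $\mathrm{PSL}(n,\R)$ and diffeomorphisms of the circle. \emph{Publ. Math. IH\'ES}, 106:139--213, 2007.

\bibitem[MZ19]{MZ19} G.~Martone and T.~Zhang. Positively ratioed representations. \emph{Comment. Math. Helv.}, 94:273--345, 2019.

\bibitem[Nol24]{Nol24} A.~Nolte. Metrics on Hitchin components from H\"older distortion. Preprint, arXiv:2402.16584.

\bibitem[Pol91]{Pol91} M.~Pollicott. Some applications of thermodynamic formalism to manifolds with constant negative curvature. \emph{Adv. Math.}, 85:161--192, 1991.

\bibitem[PS17]{PS17} R.~Potrie and A.~Sambarino. Eigenvalues and entropy of a Hitchin representation. \emph{Invent. Math.}, 209:885--925, 2017.

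\bibitem[PS24]{PS24} M.~Pollicott and R.~Sharp. Zeta functions in higher Teichm\"uller theory. \emph{Math. Z.}, 306, Paper No.~37, 2024.

\bibitem[PSW21]{PSW21} M.~B. Pozzetti, A.~Sambarino, and A.~Wienhard. Conformality for a robust class of non-conformal attractors. \emph{J. Reine Angew. Math.}, 774:1--51, 2021.

\bibitem[PSW23]{PSW23} M.~B. Pozzetti, A.~Sambarino, and A.~Wienhard. Anosov representations with Lipschitz limit set. \emph{Geom. Topol.}, 27:3303--3360, 2023.

\bibitem[Rue76]{Rue76} D.~Ruelle. Zeta-functions for expanding maps and Anosov flows. \emph{Invent. Math.}, 34:231--242, 1976.

\bibitem[Sam24]{Sam24} A.~Sambarino. A report on an ergodic dichotomy. \emph{Ergodic Theory Dyn. Syst.}, 44:236--289, 2024.

\bibitem[Sel56]{Sel56} A.~Selberg. Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series. \emph{J. Indian Math. Soc.}, 20:47--87, 1956.

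\end{thebibliography}

\end{document}
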